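\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{conv}[thm]{Convention}
\newtheorem{prob}[thm]{Problem}
\newtheorem{const}[thm]{Construction}

\DeclareMathOperator{\stab}{Stab}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Residual finiteness of one-relator products with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a one-relator product $(A*B)/\ncl{w^n}$ with $n\geq 2$ is residually finite whenever its factors are finitely generated, locally indicable and residually finite. This establishes the analogue of Baumslag's conjecture for free products. We also show that the group is cubulated and virtually special when its factors are locally indicable, hyperbolic and cubulated.
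\end{abstract}

\maketitle

\section{Introduction}

A \emph{one-relator product} is a group $(A*B)/\ncl{r}$ where $r$ is not conjugate into either factor. Much of the theory of one-relator groups carries over when $A$ and $B$ are \emph{locally indicable}, meaning that each nontrivial finitely generated subgroup maps onto $\Z$ \cite{Bro84,How81,How82}. A notable omission has been Baumslag's conjecture \cite{Bau67}, proven by Wise \cite{Wis21}, that one-relator groups with torsion are residually finite. We supply the corresponding theorem for free products.

\begin{thm}\label{thm:rf}
Let $A$ and $B$ be finitely generated locally indicable groups. Suppose $w\in A*B$ is not conjugate into a factor, let $n\geq 2$, and let
\[ G=(A*B)/\ncl{w^n}. \]
If $A$ and $B$ are residually finite, then $G$ is residually finite, and $A$ and $B$ are separable in $G$.
\end{thm}

Since the factors embed in $G$, their residual finiteness is necessary. The Baumslag--Solitar group $\langle a,b\mid ba^2b^{-1}a^{-3}\rangle$ shows that the theorem fails for $n=1$. The factors may be, for instance, any knot groups, pure braid groups, or poly-$\Z$ groups.

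Wise's theorem is the case of free factors, and Pride treated certain relators of a special shape \cite{Pri08}. The best general result has been that of Einstein and Ng, who prove residual finiteness for $C'(\frac16)$ quotients of free products of residually finite groups \cite{EN21}. For an arbitrary $w$, that condition requires $n\geq 6$. The group $G$ has long been known to be hyperbolic relative to its factors, but this alone cannot suffice in view of the recent construction of a hyperbolic group that is not residually finite \cite{OAI26}.

We obtain Theorem~\ref{thm:rf} from the following action, which exists whether or not the factors are residually finite.

\begin{thm}\label{thm:action}
Let $A$, $B$ and $G$ be as in the first two sentences of Theorem~\ref{thm:rf}. Then $G$ acts cocompactly on a CAT(0) cube complex $C$ so that:
\begin{enumerate}
\item $A$ and $B$ are stabilizers of vertices.
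\item Each vertex stabilizer is finite, or virtually $\Z$, or conjugate to $A$ or $B$.
\item Each cube of positive dimension has finite stabilizer.
\end{enumerate}
\end{thm}

A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Extending work of Lauer and Wise \cite{LW13}, Stucky proved that $G$ is cubulated when its factors are cubulated and $n\geq 4$ \cite{Stu21}. He asks whether this holds for $n=2,3$, and whether $G$ is virtually special when its factors are. We answer both questions for hyperbolic factors.

\begin{thm}\label{thm:special}
Let $G$ be as in Theorem~\ref{thm:action}, and suppose $A$ and $B$ are hyperbolic and cubulated. Then $G$ is hyperbolic, cubulated and virtually special. In particular, $G$ is linear over $\Z$.
\end{thm}

We do not settle Stucky's questions for factors that are not hyperbolic. For those factors, Theorem~\ref{thm:rf} gives the residual finiteness that a positive answer would provide, with no cubical hypothesis.

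Our approach is that of Gaster and Wise \cite{GW18}. They regard the complex with relator $w^n$ as a branched cover of the complex with relator $w$. A free face downstairs then yields $n$ free faces upstairs, and each edge downstairs yields \emph{divisive trees}, alongside which run the walls. We use the same walls in the Bass--Serre tree modulo $\ncl{w^n}$. The free faces come from a left-ordering, as they do in \cite{DH91,HeW16,HS20}.

Gaster and Wise need an additional 3-collapsing hypothesis to control stabilizers in the dual cube complex. We use the ordering instead. It assigns a height to each wall, and the largest height of a wall separating two vertices behaves like an ultrametric whose balls are convex. This rules out nonelementary stabilizers (Proposition~\ref{prop:elementary}). The work of Groves--Manning and Einstein--Groves on improper actions \cite{GM23,EG22} then completes the proofs.

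\section{The branched complex}

\begin{conv}
Throughout, $A$ and $B$ are finitely generated and locally indicable, and $n\geq 2$. Passing to a conjugate and a root, which can only increase $n$, we assume that $w=x_1\cdots x_\ell$ is cyclically reduced and is not a proper power. So $\ell\geq 2$, and the $x_i$ lie alternately in $A-\{1\}$ and $B-\{1\}$. Let $p_0=1$ and $p_i=x_1\cdots x_i$. Let
\[ Q=(A*B)/\ncl{w} \qquad\text{and}\qquad K=\ker(G\rightarrow Q). \]
We write $\bar g$ for the image in $Q$ of $g\in G$.
\end{conv}

The following collects theorems of Brodski\u{\i} and Howie \cite{Bro84,How81,How82}.

\begin{thm}\label{thm:howie}
The factors $A$ and $B$ embed in $Q$, the group $Q$ is locally indicable, and no nonempty proper subword of $w$ is trivial in $Q$.
\end{thm}

Thus $A$ and $B$ embed in $G$, and their conjugates intersect $K$ trivially. Moreover $p_0,\ldots,p_{\ell-1}$ have distinct images in $Q$. Locally indicable groups are left-orderable \cite{BH72}, and we fix a left-invariant total order on $Q$.

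Let $T$ be the Bass--Serre tree of $A*B$. Its edges are the elements $f\in A*B$, and $f$ joins the vertices $fA$ and $fB$. The edges $p_0,p_1,\ldots,p_{\ell-1}$ form a path that is a fundamental domain for the axis of $w$.

\begin{lem}\label{lem:order}
The element $w$ has order $n$ in $G$.
\end{lem}
\begin{proof}
The subgroup $M=\ncl{w}$ acts freely on $T$, so $M=\pi_1(M\backslash T)$. Counting signed traversals of the edge $p_0$ gives a homomorphism $M\rightarrow\Z/n$. It sends $w$ to $\pm1$, since the $p_i$ are distinct in $Q$. It kills the $n$th power of each conjugate of $w$, and hence kills $\ncl{w^n}$.
\end{proof}

\begin{const}
Let $X^1=\ncl{w^n}\backslash T$. Its edges are the elements $g\in G$, and $g$ joins $gA$ to $gB$. For each coset $g\langle w\rangle$, attach a 2-cell along the closed path whose edges are
\[ gw^jp_i \qquad (0\leq j<n,\ \ 0\leq i<\ell), \]
in lexicographic order. Call the resulting complex $X$.

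Since $\pi_1X^1=\ncl{w^n}$, the complex $X$ is simply-connected. Each 2-cell has perimeter $L=n\ell$, and by Lemma~\ref{lem:order} its boundary path repeats no edge. The group $G$ acts freely and transitively on the edges. The stabilizer of a 2-cell is a conjugate of $\langle w\rangle$, and it rotates the boundary path through multiples of $\ell$ edges.

The same construction with $n=1$ gives a complex for $Q$. The complex $X$ is a branched cover of it, with deck group $K$ and with branching degree $n$ at the center of each 2-cell.
\end{const}

A graph is \emph{fine} if any two vertices are joined by only finitely many embedded paths of each length. The following comes from the isoperimetric inequality of Duncan and Howie \cite{DH91}; see \cite{Stu21}.

\begin{thm}\label{thm:relhyp}
The group $G$ is hyperbolic relative to $\{A,B\}$.
\end{thm}

The barycentric subdivision of $X^1$ is the coned-off Cayley graph of $(G,\{A,B\})$ for the empty relative generating set. Hence $X^1$ is hyperbolic and fine \cite{Bow12,Hru10}. We write $\dist$ for its metric, and geodesics are always taken in $X^1$.

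\begin{defn}
The \emph{height} of the edge $g$ is $\hgt(g)=\bar g\in Q$. The height of a nontrivial path or of a 2-cell is the largest height of its edges.

The boundary of a 2-cell $R$ has $\ell$ distinct heights, each occurring $n$ times at regular intervals. The $n$ edges of largest height are the \emph{top edges} of $R$. The $n$ paths between consecutive top edges are the \emph{arcs} of $R$.
\end{defn}

Note that $\hgt(gc)=\bar g\hgt(c)$ for each edge, path or 2-cell $c$, so $K$ preserves heights. Let $p_m$ be the largest of $p_0,\ldots,p_{\ell-1}$ in $Q$. The edge $g$ lies on the $\ell$ cells $gp_i^{-1}\langle w\rangle$, whose heights are $\bar g\,\bar p_i^{-1}\bar p_m$. It is a top edge of exactly one of them, and the others are strictly higher than $g$. This gives the collapsing property on which everything below rests.

\begin{lem}\label{lem:collapse}
Let $Z$ be a finite set of 2-cells of $X$, and let $R\in Z$ have the largest height. Then all $n$ top edges of $R$ are free faces: they lie on no other cell of $Z$.
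\end{lem}
\begin{proof}
Any other 2-cell containing a top edge of $R$ is strictly higher than $R$.
\end{proof}

\begin{exmp}
Let $A=\langle a\rangle$, $B=\langle b\rangle$ and $w=ab$. Then $X$ is the tiling of the hyperbolic plane by ideal $2n$-gons, with the ideal vertices included. We have $Q=\Z$. The sides of a polygon of height $q$ have heights alternating between $q-1$ and $q$.
\end{exmp}

\section{Blocks}

\begin{defn}
For $q\in Q$, let $X_{<q}$ be the graph consisting of all vertices of $X$ and all edges of height less than $q$. Define $X_{\leq q}$ likewise. A \emph{$q$-block} is a component of $X_{<q}$.

Let $F_q$ be the bipartite graph with a vertex for each $q$-block and a vertex for each 2-cell of height $q$. For each arc $\alpha$ of such a cell $R$, an edge of $F_q$ joins $R$ to the $q$-block containing $\alpha$.
\end{defn}

A path in $X_{\leq q}$ determines a walk in $F_q$. The walk waits at a block while the path runs along lower edges, and it passes through $R$ when the path traverses a top edge of $R$. The components of $F_q$ correspond to those of $X_{\leq q}$.

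\begin{lem}\label{lem:forest}
The graph $F_q$ is a forest.
\end{lem}
\begin{proof}
An embedded cycle in $F_q$ passes through distinct 2-cells $R_1,\ldots,R_k$ with $k\geq1$, and it enters and leaves each along different arcs. Travel along $\partial R_i$ from one of these arcs to the other, and connect these paths within the intervening blocks. We obtain a closed path in $X_{\leq q}$. Let $z$ be the associated cycle with $\Z/2$ coefficients. For each $i$, the cycle $z$ contains at least one, but not all, of the top edges of $R_i$.

As $X$ is simply-connected, $z=\sum_{R\in Z}\partial R$ for a finite set $Z$ of 2-cells. By Lemma~\ref{lem:collapse}, the top edges of each highest cell of $Z$ all appear in $z$. So every cell of $Z$ has height at most $q$. Some top edge of $R_1$ appears in $z$ and thus lies on a cell of $Z$, which can only be $R_1$. Therefore $R_1$ is a highest cell of $Z$, and all its top edges appear in $z$. This is a contradiction.
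\end{proof}

Let $R$ have height $q$. By Lemma~\ref{lem:forest}, deleting the open top edges of $R$ cuts the component of $X_{\leq q}$ containing $\partial R$ into exactly $n$ pieces, one containing each arc. We call these the \emph{branches} at $R$.

\begin{lem}\label{lem:geodesic}
The endpoints of a geodesic of height $q$ lie in distinct $q$-blocks. Consequently, no path with the same endpoints has smaller height.
\end{lem}
\begin{proof}
Suppose $\gamma$ is a geodesic of height $q$ whose endpoints lie in the same $q$-block. Choose a 2-cell $R$ of height $q$ with a top edge on $\gamma$. Collapsing each branch at $R$ to a point yields a cycle of length $n$. The image of $\gamma$ is a nontrivial closed walk in this cycle that repeats no edge, so it goes around exactly once. Hence $\gamma$ has a subpath
\[ e_1\sigma_1e_2\cdots\sigma_{n-1}e_n, \]
where the $e_i$ are the top edges of $R$, each $\sigma_i$ joins the endpoints of an arc, and the whole subpath joins the endpoints of the remaining arc.

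The stabilizer of $R$ permutes the arcs transitively, so the endpoints of each arc are the same distance $\delta$ apart. Our subpath has length at least $n+(n-1)\delta$. This exceeds $\delta$ since $n\geq2$, so $\gamma$ is not a geodesic.
\end{proof}

\section{Divisive trees and walls}

\begin{defn}
A \emph{gallery of height $q$} is a sequence $e_0,R_1,e_1,\ldots,R_k,e_k$, where each $e_i$ is an edge of height $q$, each $R_i$ is a 2-cell containing $e_{i-1}$ and $e_i$, and $e_{i-1}\neq e_i$ and $R_i\neq R_{i+1}$. Its \emph{length} is $k$.
\end{defn}

Galleries are the immersed paths in the divisive trees of \cite{GW18}. The next two lemmas show that these trees are indeed trees, and that they are undistorted.

\begin{lem}\label{lem:gallery}
Consider a gallery of height $q$ and length $k\geq1$. Let $t\geq q$ be the largest height of its 2-cells.
\begin{enumerate}
\item If $t=q$ then $k=1$.
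\item If $t>q$ then $e_0$ and $e_k$ lie in distinct $t$-blocks. The 2-cells on the segment of $F_t$ joining these blocks are the $R_i$ of height $t$, in order.
\end{enumerate}
In either case $e_0\neq e_k$.
\end{lem}
\begin{proof}
The first statement holds since each $e_i$ lies on only one 2-cell of height $q$.

We prove the second by induction on $k$. The boundary of each $R_i$ of height less than $t$ lies in a single $t$-block. If $R_i$ has height $t$, then each of its arcs contains exactly one edge of height $q$, so $e_{i-1}$ and $e_i$ lie on different arcs. The gallery thus determines a walk in $F_t$ that does not backtrack at a 2-cell.

Suppose it backtracks at a block, between successive cells $R_i$ and $R_j$ of height $t$. Then $R_i=R_j$, and $e_i$ and $e_{j-1}$ lie on the same arc, so $e_i=e_{j-1}$. We have $j>i+1$ since $R_i\neq R_{i+1}$. So the gallery from $e_i$ to $e_{j-1}$ has positive length less than $k$ and equal ends, contrary to the inductive hypothesis. The walk is therefore a segment of the forest $F_t$.
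\end{proof}

\begin{lem}\label{lem:undistorted}
There is a constant $\mu$ such that $k\leq\mu(\dist(x,y)+1)$ for every gallery of length $k$ and all vertices $x\in e_0$ and $y\in e_k$.
\end{lem}
\begin{proof}
The 2-cells of a gallery have $r\leq\ell$ distinct heights. Let $\mu_0=1$ and $\mu_r=1+(L+2)\mu_{r-1}$. We prove the inequality with the constant $\mu_r$ by induction on $r$. It is clear when $k\leq1$, so we may assume we are in the second case of Lemma~\ref{lem:gallery}.

Let $\gamma$ be a geodesic from $x$ to $y$, and let $d=|\gamma|$. The gallery provides a path from $x$ to $y$ in $X_{\leq t}$, so $\gamma\subset X_{\leq t}$ by Lemma~\ref{lem:geodesic}. Suppose the gallery has $s$ cells of height $t$. By Lemma~\ref{lem:gallery}, the path $\gamma$ traverses a top edge of each of them, and it first reaches these top edges in order. In particular $s\leq d$.

Cut $\gamma$ at a vertex of the first top edge it traverses in each of these cells. This gives subpaths of lengths $d_0,\ldots,d_s$ with $\sum d_j=d$. Deleting the $s$ cells from the gallery leaves galleries of lengths $k_0,\ldots,k_s$, each involving fewer than $r$ heights. The ends of the $j$th gallery are within $L/2$ of the ends of the $j$th subpath. Hence $k_j\leq\mu_{r-1}(d_j+L+1)$, and
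\[ k=s+\sum_j k_j\leq d+\mu_{r-1}\big(d+(d+1)(L+1)\big)\leq\mu_r(d+1). \qedhere \]
\end{proof}

\begin{const}[Walls]
Divide each edge of $X$ into two \emph{half-edges}. Let $R$ be a 2-cell and let $q$ be a height occurring in $\partial R$. The $n$ edges of height $q$ cut $\partial R$ into $n$ paths. For each such path, join the two half-edges adjacent to its ends by a \emph{chord} in $R$. Each half-edge is then on exactly one chord in each 2-cell containing it, and each chord joins halves of distinct edges of the same height.

A \emph{wall} is a component $W$ of the graph whose vertices are the half-edges and whose edges are the chords. All half-edges of $W$ have the same height, which we call $\hgt(W)$. A path in $W$ without backtracking determines a gallery of the same length.

Mark the midpoint of each half-edge of $W$. The boundary of each 2-cell contains an even number of marked points. Since $X$ is simply-connected, each closed path crosses them an even number of times. They therefore divide $X^1$ into two closed \emph{halfspaces}. Two vertices are \emph{separated} by $W$ exactly when a path between them crosses the marked points an odd number of times.
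\end{const}

\begin{lem}\label{lem:wall stabilizer}
There are finitely many $G$-orbits of walls. For each wall $W$, the subgroup $\stab(W)$ lies in $K$, has finitely many orbits of half-edges in $W$, and is relatively quasiconvex in $G$.
\end{lem}
\begin{proof}
There are two $G$-orbits of half-edges, and each half-edge lies in one wall. So there are at most two orbits of walls, and at most two $\stab(W)$-orbits of half-edges in $W$. If $gW=W$ then $\bar g\hgt(W)=\hgt(W)$, so $g\in K$.

Thus $\stab(W)$ acts properly and cocompactly on the connected locally finite graph $W$. By Lemma~\ref{lem:undistorted}, its orbit map to $X^1$ is a quasi-isometric embedding. The orbit map $G\rightarrow X^1$ is Lipschitz, so $\stab(W)$ is undistorted in $G$. It is therefore relatively quasiconvex by \cite[Thm~1.5]{Hru10}.
\end{proof}

\begin{lem}\label{lem:separate}
Let $x$ and $y$ be vertices in the same component of $X_{\leq q}$. Suppose the segment of $F_q$ joining their blocks passes through $s$ cells of height $q$. Then at least $s$ walls of height $q$ separate $x$ from $y$.
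\end{lem}
\begin{proof}
Let $Y$ be this component of $X_{\leq q}$, and let $R$ be one of the $s$ cells. Then $x$ and $y$ lie in different branches at $R$. Let $\alpha$ be the arc in the branch of $x$, and let $W$ be the wall containing the chord $c$ that joins the two half-edges adjacent to $\alpha$.

We claim these are the only half-edges of $W$ in $Y$. Consider a nontrivial path in $W$ without backtracking, from an end of $c$ to a half-edge in $Y$. Let $t$ be the largest height of a 2-cell in the associated gallery. If $t>q$ then $Y$ lies in a single $t$-block, contrary to Lemma~\ref{lem:gallery}. So $t=q$, the gallery has the single 2-cell $R$, and the path is $c$. This proves the claim.

A path in $Y$ from $x$ to $y$ thus crosses $W$ exactly when it enters or leaves the branch of $x$, which happens an odd number of times. So $W$ separates $x$ from $y$. The claim also shows that distinct choices of $R$ give distinct walls.
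\end{proof}

\section{The dual cube complex}

Let $C$ be the CAT(0) cube complex dual to the walls of $X^1$ \cite{Sag95,HW14}. A vertex of $C$ is a choice of one halfspace for each wall. The combinatorial distance between two vertices is the number of walls on which their choices differ, and we say these walls \emph{separate} them. Each vertex $x$ of $X$ determines a vertex of $C$, which chooses the halfspaces containing $x$. We also denote it by $x$.

\begin{defn}
For distinct vertices $\xi,\eta$ of $C$, let $\hgt(\xi,\eta)\in Q$ be the largest height of a wall separating them.
\end{defn}

Observe that $\hgt(g\xi,g\eta)=\bar g\hgt(\xi,\eta)$. For distinct $\xi,\eta,\zeta$, a wall separating $\xi$ from $\eta$ separates one of them from $\zeta$, so
\begin{equation}\label{eq:ultrametric}
\hgt(\xi,\eta)\leq\max\{\hgt(\xi,\zeta),\hgt(\eta,\zeta)\}.
\end{equation}

\begin{lem}\label{lem:height of geodesic}
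Distinct vertices $x,y$ of $X$ determine distinct vertices of $C$. If $\gamma$ is a geodesic joining them, then $\hgt(x,y)=\hgt(\gamma)$.
\end{lem}
\begin{proof}
By Lemmas~\ref{lem:geodesic} and~\ref{lem:separate}, some wall of height $\hgt(\gamma)$ separates $x$ from $y$. Every wall separating them crosses $\gamma$, and so has height at most $\hgt(\gamma)$.
\end{proof}

We use the following form of the relative cocompactness theorem of Hruska and Wise \cite[Thm~7.12]{HW14}.

\begin{thm}\label{thm:HW}
Let $G$ be hyperbolic relative to a finite collection $\mathcal P$, and act properly and cocompactly on a length space $\Gamma$. Suppose $\Gamma$ has a $G$-invariant wallspace structure with finitely many orbits of walls, and the stabilizer of each wall is relatively quasiconvex and acts cocompactly on that wall. For each $P\in\mathcal P$, fix a $P$-orbit in $\Gamma$. Let $C_*(P)$ be the subcomplex of the dual cube complex spanned by the vertices that choose only halfspaces having unbounded intersection with some finite neighborhood of this orbit. Then the dual cube complex is covered by the $G$-translates of a compact subcomplex and of the $C_*(P)$.
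\end{thm}

\begin{prop}\label{prop:cocompact}
The action of $G$ on $C$ is cocompact.
\end{prop}
\begin{proof}
Let $\Gamma$ be the Cayley graph of $G$ with respect to the union of finite sets of nontrivial generators of $A$ and of $B$. Define $\pi:\Gamma\rightarrow X^1$ as follows. The vertex $g$ maps to $gA$. Edges labelled by generators of $A$ are collapsed. For a generator $b$ of $B$, the edge from $g$ to $gb$ maps onto the path from $gA$ to $gbA$ formed by the edges $g$ and $gb$ of $X$.

The map $\pi$ is equivariant and surjective. So the preimages of the halfspaces form a wallspace structure on $\Gamma$ whose dual is $C$. Each marked point has finite preimage, so the hypotheses of Theorem~\ref{thm:HW} hold by Theorem~\ref{thm:relhyp} and Lemma~\ref{lem:wall stabilizer}.

Let $P$ be $A$ or $B$, let $x$ be the vertex of $X$ that it fixes, and let $W$ be a wall. Any finite neighborhood of $P$ in $\Gamma$ lies in $PD$ for some compact $D\subset\Gamma$. Choose a finite connected subgraph $Y\subset X^1$ containing $x$ and $\pi(D)$. If $W$ crosses $pY$ for some $p\in P$, then $\bar p\hgt(e)=\hgt(W)$ for some edge $e$ of $Y$. As $P$ embeds in $Q$, this holds for only finitely many $p$. For all other $p\in P$, the set $\pi(pD)$ is disjoint from the halfspace of $W$ that does not contain $x$.

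Hence only the halfspace containing $x$ has unbounded intersection with a finite neighborhood of $P$. So $C_*(P)$ is the single vertex $x$, and the result follows from Theorem~\ref{thm:HW}.
\end{proof}

We now turn to stabilizers, beginning with the elements that preserve heights.

\begin{prop}\label{prop:kernel}
Each infinite order element $g\in K$ has unbounded orbits in $C$.
\end{prop}
\begin{proof}
The element $g$ fixes no vertex of $X$. Choose a vertex $x$ minimizing $\dist(x,gx)$. Let $\sigma$ be a geodesic from $x$ to $gx$, and let $q=\hgt(\sigma)$. Since $g$ preserves heights, it acts without inversions on the component $F$ of $F_q$ containing the blocks of $x$ and $gx$.

Suppose $g$ fixes a vertex of the tree $F$. Then it fixes a vertex on the segment joining the blocks of $x$ and $gx$. Stabilizers of 2-cells are finite, so this vertex is a block, and $\sigma$ passes through it. Write $\sigma=\sigma_1\sigma_2$, where $\sigma_1$ ends at a vertex $x'$ of this block. The path $\sigma_2\cdot g\sigma_1$ joins $x'$ to $gx'$ and has length $|\sigma|$, so it is a geodesic by the choice of $x$. It has height $q$, and its endpoints lie in the same $q$-block. This contradicts Lemma~\ref{lem:geodesic}.

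Thus $g$ acts hyperbolically on $F$. The number of 2-cells on the segment joining the blocks of $x$ and $g^kx$ tends to infinity with $k$. By Lemma~\ref{lem:separate}, so does the number of walls separating $x$ from $g^kx$.
\end{proof}

Two loxodromic isometries of $X^1$ are \emph{independent} if they have no common fixed point at infinity.

\begin{prop}\label{prop:elementary}
No vertex of $C$ is fixed by two independent loxodromic elements of $G$.
\end{prop}
\begin{proof}
Suppose $g_1$ and $g_2$ are independent loxodromic elements fixing the vertex $\xi$. By Proposition~\ref{prop:kernel}, both $\bar g_1$ and $\bar g_2$ are nontrivial. By Lemma~\ref{lem:height of geodesic}, the vertex $\xi$ does not come from a vertex of $X$, since $g_1$ would then fix that vertex. We may thus define
\[ \varphi:X^0\rightarrow Q \qquad\text{by}\qquad \varphi(x)=\hgt(x,\xi). \]
Note that $\varphi(g_ix)=\bar g_i\varphi(x)$. We first show that $\varphi$ has convex sublevel sets, and then show that this prevents $\varphi$ from having a minimum on a certain finite set.

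Let $v$ be a vertex on a geodesic $\gamma$ joining distinct vertices $x$ and $y$. A wall separating $v$ from $\xi$ either separates $x$ from $\xi$ or crosses $\gamma$. In the latter case, Lemma~\ref{lem:height of geodesic} bounds its height by $\hgt(x,y)$. Applying~\eqref{eq:ultrametric}, we find
\begin{equation}\label{eq:convex}
\varphi(v)\leq\max\{\varphi(x),\varphi(y)\}.
\end{equation}

For each pair of signs $\epsilon=(\epsilon_1,\epsilon_2)$, choose a bi-infinite quasigeodesic $\lambda_\epsilon$ joining the attracting fixed points of $g_1^{\epsilon_1}$ and $g_2^{\epsilon_2}$. By hyperbolicity there is an integer $\Delta$ with the following property. For any vertex $a$ of $\lambda_\epsilon$ and any vertex $z$ of $X$, every geodesic from $g_1^{\epsilon_1k}z$ to $g_2^{\epsilon_2k}z$ passes within $\Delta$ of $a$, provided $k$ is sufficiently large. How large $k$ must be depends on $a$ and $z$, but $\Delta$ does not.

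Choose vertices $a_\epsilon,b_\epsilon$ on $\lambda_\epsilon$ with $\dist(a_\epsilon,b_\epsilon)>2\Delta$. Let $E_\epsilon$ be the set of vertices on embedded paths from $a_\epsilon$ to $b_\epsilon$ of length at most $\dist(a_\epsilon,b_\epsilon)+4\Delta$. Since $X^1$ is fine, $E_\epsilon$ is finite.

Any geodesic that meets the $\Delta$-balls about both $a_\epsilon$ and $b_\epsilon$ contains a vertex of $E_\epsilon$. Indeed,take a minimal subpath joining the two balls. It has length at most $\dist(a_\epsilon,b_\epsilon)+2\Delta$, and its interior misses both balls. Extending it by geodesics to the two centers gives an embedded path of the required length.

Let $E$ be the union of the four sets $E_\epsilon$, and choose $z\in E$ minimizing $\varphi$. As $\bar g_i\neq1$ and the order is left-invariant, there is a sign $\epsilon_i$ with $\bar g_i^{\epsilon_i}\varphi(z)<\varphi(z)$. It follows that
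\[ \varphi(g_i^{\epsilon_ik}z)<\varphi(z) \qquad\text{for all $k\geq1$ and $i=1,2$.} \]
For large $k$, a geodesic from $g_1^{\epsilon_1k}z$ to $g_2^{\epsilon_2k}z$ contains a vertex $v\in E$. By~\eqref{eq:convex} we have $\varphi(v)<\varphi(z)$, contradicting the choice of $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:action}]
The action is cocompact by Proposition~\ref{prop:cocompact}. By Lemma~\ref{lem:height of geodesic}, each vertex of $X$ has the same stabilizer in $C$ as in $X$. This proves~(1).

Let $V$ be the stabilizer of a vertex $\xi$ of $C$. A subgroup of a relatively hyperbolic group is finite, or virtually $\Z$, or conjugate into a peripheral subgroup, or else it contains two independent loxodromic elements \cite{Tuk94,Bow12}. Proposition~\ref{prop:elementary} excludes the last possibility.

Suppose then that $V$ is infinite and fixes a vertex $x$ of $X$. If $\xi\neq x$, then $V$ permutes the finitely many walls separating $\xi$ from $x$, so a finite index subgroup of $V$ stabilizes a wall. By Lemma~\ref{lem:wall stabilizer}, this subgroup lies in $K\cap\stab(x)=1$, which is impossible. So $\xi=x$, and $V$ is conjugate to $A$ or $B$. This proves~(2).

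Finally, the stabilizer of a cube of positive dimension has a finite index subgroup $V_0$ that fixes a vertex and stabilizes a wall. By Lemma~\ref{lem:wall stabilizer} and Proposition~\ref{prop:kernel}, every element of $V_0$ has finite order. The factors are torsion-free, so~(2) shows that $V_0$ is finite. This proves~(3).
\end{proof}

\section{Residual finiteness and specialness}

Let $G$ be hyperbolic relative to a finite collection $\mathcal P$. An action of $G$ on a CAT(0) cube complex is \emph{relatively geometric} if it is cocompact, each member of $\mathcal P$ fixes a point, and each infinite cube stabilizer is conjugate to a finite index subgroup of a member of $\mathcal P$. The following is due to Einstein and Groves \cite{EG22}.

\begin{thm}\label{thm:EG}
Suppose $(G,\mathcal P)$ acts relatively geometrically on a CAT(0) cube complex, and each member of $\mathcal P$ is residually finite. Then $G$ is residually finite, and each full relatively quasiconvex subgroup is separable. In particular, each member of $\mathcal P$ is separable.
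\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:rf}]
By Theorem~\ref{thm:action}, there are finitely many conjugacy classes of infinite vertex stabilizers in $C$ other than those of $A$ and $B$. Each such stabilizer is virtually $\Z$. It is not conjugate into a factor, as we saw in proving~(2), so it contains a loxodromic element. It therefore has finite index in a unique maximal virtually cyclic subgroup of $G$.

Let $U_1,\ldots,U_r$ represent the distinct conjugacy classes of these maximal subgroups. By repeated application of \cite[Cor~1.7]{Osi06b}, the group $G$ is hyperbolic relative to
\[ \mathcal P=\{A,B,U_1,\ldots,U_r\}. \]
Each $U_i$ has a finite orbit in $C$, and hence fixes a point. So the action of $(G,\mathcal P)$ on $C$ is relatively geometric by Theorem~\ref{thm:action}. Every member of $\mathcal P$ is residually finite, and Theorem~\ref{thm:EG} applies.
\end{proof}

For hyperbolic factors we use the following theorem of Groves and Manning \cite[Thm~D]{GM23}.

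\begin{thm}\label{thm:GM}
Suppose a hyperbolic group acts cocompactly on a CAT(0) cube complex, and each cube stabilizer is quasiconvex and virtually special. Then the group is virtually special.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
The group $G$ is hyperbolic relative to hyperbolic subgroups, so it is hyperbolic, and $A$ and $B$ are quasiconvex \cite{Osi06a}. The factors are virtually special by Agol's theorem \cite{Ago13}. By Theorem~\ref{thm:action}, every other cube stabilizer is conjugate to a factor or is virtually cyclic, and so is also quasiconvex and virtually special.

By Theorem~\ref{thm:GM}, a finite index subgroup of $G$ is the fundamental group of a compact special cube complex. Hence $G$ is linear over $\Z$ \cite{HaW08}. A hyperbolic group with a cubulated finite index subgroup is itself cubulated \cite[Lem~7.14]{Wis21}.
\end{proof}

We do not know whether the subgroups $U_i$ are ever needed.

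\begin{prob}
Can an infinite virtually cyclic subgroup that is not conjugate into a factor fix a vertex of $C$? By Proposition~\ref{prop:kernel}, such a subgroup would have finite intersection with $K$.
\end{prob}

\end{document}
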